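\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\DeclareMathAlphabet{\mathbfit}{OML}{cmm}{b}{it}
\def\I{\mathbfit I}
\def\cx{\mathbfit c}
\def\J{\mathbfit J}
\def\|{\,{|}\,}
\DeclareMathOperator{\scr}{sc}
\newcommand\E{\mathbb E\,}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\makeatletter\def\@biblabel#1{#1.}\makeatother

\title{\bf Polynomial lower bounds for secret sharing on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The complexity, or information ratio, of a graph with maximal degree $d$ is
at most $(d+1)/2$ by Stinson's bound. The graphs known to attain this bound
have exponentially many vertices in $d$, and the best lower bound for graphs
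on $n$ vertices has been $\Omega(\log n)$. We construct $d$-regular graphs on
$12d^3$ vertices with complexity exactly $(d+1)/2$. This gives the lower bound
$\Omega(n^{1/3})$ for arbitrary, not necessarily linear, schemes. Girth $g$
can be achieved with $O(d^{g+1})$ vertices, in place of the tower-type number
of Csirmaz and Ligeti. Next we show that for large girth no construction is
needed: \emph{every} $d$-regular graph of girth at least $2d+2$ attains
Stinson's bound. More generally, covering by stars gives an optimal scheme
for every graph of maximal degree $d$ and of such a girth. These results use
Shannon inequalities only. Finally, using the copy lemma, we prove that every
bipartite graph with minimal degree $d$ and no four-cycle has complexity at
least $\sqrt d/10$.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Motivation and notions}

In a secret sharing scheme a dealer hands out shares of a secret so that some
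coalitions can recover it, while the others learn nothing about it. How long
the shares must be is poorly understood even in the simplest case, when the
minimal coalitions that can recover the secret are pairs, that is, the edges
of a graph. Graphs in this paper are finite and simple, and have no isolated
vertices.

\begin{definition}
A \emph{perfect secret sharing scheme} on the graph $G=(V,E)$ consists of
jointly distributed random variables with finite ranges: a non-constant
secret $\xi_s$, and a share $\xi_v$ for each $v\in V$. It is required that
\begin{itemize}
\item[(i)] the shares at the two ends of any edge determine $\xi_s$;
\item[(ii)] the shares of any independent vertex set are, jointly,
stochastically independent of $\xi_s$.
\end{itemize}
\end{definition}

\begin{definition}
With $\mathbf H$ denoting Shannon entropy, the \emph{complexity} $\cx(G)$ is
the infimum of $\max_{v}\mathbf H(\xi_v)/\mathbf H(\xi_s)$ over all such
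schemes on $G$.
\end{definition}

We study two questions. How large can the complexity of a graph on $n$
vertices be? And what is the complexity of a graph without short cycles?

\subsection{Related works}

General background can be found in the survey \cite{beimel}. The standard
upper bound comes from stars. A \emph{fractional star cover} of $G$ puts
non-negative weights on the star subgraphs of $G$ so that each edge gets total
weight at least $1$. The \emph{load} of a vertex is the total weight of the
stars containing it. The \emph{star cover rate} $\scr(G)$ is the smallest
possible value of the maximal load.

\begin{theorem}[Stinson \cite{stinson}]\label{thm:stinson}
Every graph $G$ satisfies $\cx(G)\le\scr(G)$. In particular, if the maximal
degree is $d$, then $\cx(G)\le(d+1)/2$. \qed
\end{theorem}

Blundo et al.\ \cite{bssv}, building on van Dijk \cite{dijk}, proved that the
value $(d+1)/2$ is attained by certain $d$-regular graphs on about $6^d$
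vertices. Csirmaz \cite{cube} showed that the $d$-dimensional cube has
complexity $d/2$. Gyarmati and Ligeti \cite{gyl} attained Stinson's bound on
$2^d$ vertices, and on $3\cdot2^{d-1}$ vertices with regular graphs. Each of
these results gives $\cx(G)=\Omega(\log n)$, and to our knowledge no better
lower bound was known for any family of graphs. The general upper bound is
$O(n/\log n)$ \cite{ep}. Polynomial lower bounds were available in other
settings: $\Omega(\sqrt n)$ for \emph{linear} schemes on graphs \cite{bgp},
and bounds for arbitrary schemes on $k$-uniform hypergraphs with $k\ge3$
\cite{beimelhyper}. For general access structures Csirmaz's bound
$\Omega(n/\log n)$ \cite{large} was recently improved to $\Omega(n)$ by
Williamson \cite{williamson}; there the minimal qualified sets are large.

As for girth, Csirmaz and Tardos \cite{cst} proved $\cx(G)=\scr(G)<2$ for
trees. The complexity is also below $2$ when the girth is at least six and no
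two vertices of degree at least three are adjacent \cite{csl}. Our starting
point is the paper \cite{girth} of Csirmaz and Ligeti, who showed that large
girth alone does not bound the complexity. They defined a family
$\mathcal G_d$ of $d$-regular graphs of complexity $(d+1)/2$, and found in it
graphs of any girth $g$. The size of these graphs is a tower of exponentials
whose height grows with $d$, and they asked whether about $d^g$ vertices
suffice.

We improve on these results in three ways.
\begin{itemize}
\item Stinson's bound is attained by a $d$-regular graph of girth at least six
on $n=12d^3$ vertices, so that $\cx(G)>n^{1/3}/5$. It is also attained by a
$d$-regular graph of girth at least $g$ on at most $96d^{g+1}$ vertices
(Corollary \ref{cor:small}). We do not require these graphs to be in
$\mathcal G_d$, whose members all have more than $5^{d-1}$ vertices.
\item The equality $\cx(G)=\scr(G)$ holds for every graph of maximal degree
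$d$ and girth at least $2d+2$ (Theorem \ref{thm:girth}). This extends the
equality for trees, and shows that all $d$-regular graphs of such a girth
attain Stinson's bound.
\item For a bipartite graph of minimal degree $d$, the absence of four-cycles
already forces $\cx(G)\ge\sqrt d/10$ (Theorem \ref{thm:c4}). It follows that
a class of graphs without four-cycles has bounded complexity if and only if
it has bounded degeneracy.
\end{itemize}

The first two results come from one inequality, Lemma \ref{lemma:frame}, which
gains one unit for every edge of a suitably edge-ordered graph. It generalizes
the lower bounds for cubes in \cite{cube,gyl}, which correspond to ordering
the edges by direction. We combine it with a convexity property of point--line
incidences which Suk and Tomon \cite{st} used to construct Hasse diagrams of
large chromatic number. The third result uses the copy lemma of Zhang and
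Yeung \cite{zy,dfz}; see \cite{gr} for its earlier use on small access
structures.

\subsection{Organization}

Section \ref{sec:method} fixes the notation, and Section \ref{sec:lemmas}
proves the basic inequality. The small graphs of large complexity are
constructed in Section \ref{sec:small}. Section \ref{sec:girth} treats
arbitrary graphs of large girth, and Section \ref{sec:c4} treats graphs without
four-cycles. Section \ref{sec:conclusion} states what remains open.

\section{The entropy method}\label{sec:method}

Fix a scheme on $G$. We identify each vertex with its share, write $s$ for the
secret, and denote unions by juxtaposition. For a collection $X$ of random
variables put $f(X)=\mathbf H(X)/\mathbf H(s)$, and let
\begin{align*}
 f(X\|Z)&=f(XZ)-f(Z),\\
 \I(X;Y\|Z)&=f(XZ)+f(YZ)-f(Z)-f(XYZ).
\end{align*}
An empty $Z$ is omitted. We use the following properties.
\begin{enumerate}
\item Both quantities are non-negative, $\I(X;Y\|Z)\le f(X)$, and the chain
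rule $\I(X;YY'\|Z)=\I(X;Y\|Z)+\I(X;Y'\|YZ)$ holds.
\item For a vertex set $X$, we have $f(sX)=f(X)+1$ if $X$ is independent, and
$f(sX)=f(X)$ if it is not.
\end{enumerate}
To prove $\cx(G)\ge\alpha$ it suffices to show that in every scheme some
weighted average of the numbers $f(v)$ is at least $\alpha$. Sections
\ref{sec:lemmas}--\ref{sec:girth} use nothing about $f$ beyond properties 1
and 2. In Section \ref{sec:c4} we also add new random variables to the scheme.

For a vertex $x$ and a vertex set $C$ we abbreviate
$$
   \J(x,C)=\I(x;C\|s).
$$
This quantity is non-decreasing in $C$, and lies between $0$ and $f(x)$.

\section{Some general lemmas}\label{sec:lemmas}

Call a vertex set $C$ \emph{clear} for the edge $xy$ if both $xC$ and $yC$ are
independent sets. The empty set is clear for every edge. The first lemma is
standard.

\begin{lemma}\label{lemma:edge}
If $C$ is clear for the edge $xy$, then $\I(x;y\|sC)\ge1$. In particular,
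$f(x)\ge1$ for every vertex $x$.
\end{lemma}
\begin{proof}
The sets $xC$, $yC$ and $C$ are independent, and $xyC$ is not. By property 2,
$$
  \I(x;y\|sC)=\I(x;y\|C)+1+1-1\ge1. \qedhere
$$
\end{proof}

\begin{lemma}\label{lemma:exchange}
If $C$ is clear for the edge $xy$, and $D$ is any vertex set, then
$$
   \J(x,CD)+\J(y,xCD)\ge\J(x,C)+\J(y,D)+1 .
$$
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:edge} and the chain rule,
$$
  1\le\I(x;y\|sC)\le\I(x;yD\|sC)=\I(x;D\|sC)+\I(x;y\|sCD).
$$
The first term on the right equals $\J(x,CD)-\J(x,C)$. The second one equals
$\J(y,xCD)-\J(y,CD)$, which is at most $\J(y,xCD)-\J(y,D)$.
\end{proof}

We shall apply Lemma \ref{lemma:exchange} to one edge after another. The next
definition does the bookkeeping.

\begin{definition}
A \emph{frame} in $G$ consists of
\begin{itemize}
\item a bipartite graph $F$ with vertex classes $A$ and $B$ (isolated vertices
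are allowed here), and a linear order of its edges;
\item a graph homomorphism $u\mapsto\bar u$ from $F$ to $G$;
\item a set $P\subseteq A\cup B$, and for each $u\in P$ a neighbor $u^*$ of
$\bar u$ in $G$, the \emph{partner} of $u$.
\end{itemize}
\end{definition}

Given a frame, run the following process. Each vertex $u$ of $F$ keeps a
\emph{list} $L(u)$, which is a set of vertices of $G$. Initially
$L(b)=\{b^*\}$ for $b\in B\cap P$, and all other lists are empty. The edges of
$F$ are processed in increasing order. To process $ab$, where $a\in A$ and
$b\in B$, make the simultaneous replacements
$$
   L(a)\leftarrow L(a)\cup L(b),\qquad
   L(b)\leftarrow L(a)\cup L(b)\cup\{\bar a\}.
$$
The frame is \emph{good} if
\begin{itemize}
\item[(G1)] just before any edge $ab$ is processed, $L(a)$ is clear for
$\bar a\bar b$;
\item[(G2)] at the end, $L(a)$ is clear for $\bar aa^*$ for every
$a\in A\cap P$.
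\end{itemize}

\begin{lemma}\label{lemma:frame}
For a good frame, $\displaystyle\sum_{u\in A\cup B}f(\bar u)\ge|E(F)|+|P|$.
\end{lemma}
\begin{proof}
Follow the potential $\Phi=\sum_u\J(\bar u,L(u))$. Initially
$\Phi\ge|B\cap P|$ by Lemma \ref{lemma:edge}. Processing an edge $ab$ changes
only the terms of $a$ and $b$. By (G1) and Lemma \ref{lemma:exchange}, applied
with $C=L(a)$ and $D=L(b)$, their sum grows by at least $1$. So at the end
$\Phi\ge|B\cap P|+|E(F)|$.

On the other hand, the term of $u$ is at most $f(\bar u)$. For $a\in A\cap P$
it is at most $f(\bar a)-1$ at the end, since by (G2) and Lemma
\ref{lemma:edge}
$$
  f(\bar a)\ge\J(\bar a,a^*L(a))=\J(\bar a,L(a))+\I(\bar a;a^*\|sL(a))
   \ge\J(\bar a,L(a))+1 . \qedhere
$$
\end{proof}

To check that a frame is good we need to know what the lists contain. A walk
in $F$ is \emph{increasing} if its edges come in strictly increasing order.
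The next fact follows by induction on the number of processed edges.

\begin{fact}\label{fact:walk}
At any time, each $x\in L(u)$ is the first vertex of a walk in $G$ of the form
$$
  \bar u_0\bar u_1\dots\bar u_m\quad(u_0\in A,\ m\ge1)
  \qquad\text{or}\qquad
  u_0^*\bar u_0\bar u_1\dots\bar u_m\quad(u_0\in B\cap P,\ m\ge0),
$$
where $u_0u_1\dots u_m$ is an increasing walk in $F$ along processed edges,
and $u_m=u$. If $u\in A$, then this walk in $G$ has positive even length. \qed
\end{fact}

Conditions (G1) and (G2) concern a list $L(a)$ and an edge $\bar ay$, where
$y=\bar b$ or $y=a^*$, respectively. Appending $y$ to the walk of an element
$x\in L(a)$ gives a walk from $x$ to $y$, which we call a \emph{test walk}. A
test walk has odd length at least $3$. It is the image of an increasing walk
of $F$ with at least one edge, possibly extended at one or both ends by the
edge to the partner. Thus a frame is good provided that
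\begin{itemize}
\item[(a)] the set $\bar aL(a)$ is independent for all $a\in A$ at all times,
and
\item[(b)] no test walk has adjacent endpoints.
\end{itemize}

\section{Small graphs with large complexity}\label{sec:small}

We begin with the geometric example behind the construction. It already gives
the exponent $1/3$.

\begin{theorem}\label{thm:lines}
Let $G$ be the incidence graph of finitely many points and lines in the real
plane. In every scheme on $G$ we have $\sum_v f(v)\ge|E(G)|$.
\end{theorem}
\begin{proof}
We may assume that no line is vertical. Take $F=G$ with the identity map, let
$A$ be the set of points, $B$ the set of lines, and $P=\emptyset$. Order the
incidences by the abscissa of the point, and break ties by the slope of the
line; remaining ties are broken arbitrarily. Lists contain points only, so (a)
holds. In a test walk $a_0b_0a_1b_1\dots a_rb_r$, where $r\ge1$, the points
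move strictly to the right and the slopes strictly increase. So
$a_0a_1\dots a_r$ is a convex polygonal path, all of whose slopes are smaller
than that of $b_r$. Hence $a_0$ lies strictly above $b_r$, and (b) holds. Now
apply Lemma \ref{lemma:frame}.
\end{proof}

For example, take the lines $y=mx+c$ with integers $1\le m\le d$ and
$1\le c\le d^2$, and the points on them with $x\in\{1,\dots,d\}$. This graph
has at most $3d^3$ vertices and exactly $d^4$ edges, so its complexity is at
least $d/3$. To reach Stinson's bound exactly we pass to a periodic version of
the example, and add a 1-factor which supplies the partners.

Let $d\ge2$, and let $H$ be any $d$-regular bipartite multigraph with vertex
classes $A_0$ and $B_0$. By K\H onig's theorem its edges can be properly
colored with the colors $0,1,\dots,d-1$. In the group
$\Gamma=\mathbb Z_{2d}\times\mathbb Z_{d^2}\times\mathbb Z_3$ consider the
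distinct elements
$$
   \gamma_0=(0,0,1),\qquad \gamma_i=(i,i^2,0)\quad(1\le i\le d-1).
$$
The graph $G_H$ has vertex classes $A=A_0\times\Gamma$ and
$B=B_0\times\Gamma$. For each edge $ab$ of $H$ of color $i$, where $a\in A_0$,
and for each $\gamma\in\Gamma$, join $(a,\gamma)$ to $(b,\gamma+\gamma_i)$ by
an edge of color $i$. Every vertex of $G_H$ has exactly one edge of each
color.

\begin{claim}\label{claim:girth}
$G_H$ is a simple $d$-regular bipartite graph on $6d^3|V(H)|$ vertices. Its
girth is at least six, and at least the girth of $H$.
\end{claim}
\begin{proof}
The graph is simple as the $\gamma_i$ are distinct. A cycle of $G_H$ projects
to a closed non-backtracking walk of the same length in $H$, so the girth does
not decrease. Suppose that there is a four-cycle with consecutive colors
$i,j,k,l$. Then $\{i,k\}$ and $\{j,l\}$ are disjoint, and
$\gamma_i+\gamma_k=\gamma_j+\gamma_l$. By the third coordinate the color $0$
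occurs equally often on the two sides, so it does not occur at all. The first
coordinate gives $i+k=j+l$ as integers. Then
$i^2+k^2-j^2-l^2=((i-k)^2-(j-l)^2)/2$ is less than $d^2$ in absolute value, so
it is zero by the second coordinate. Hence $\{i,k\}=\{j,l\}$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
Every scheme on $G_H$ satisfies
$$
   \sum_{v\in G_H}f(v)\ge\frac{d+1}2\,|V(G_H)| .
$$
Hence $\cx(G_H)=(d+1)/2$.
\end{theorem}

The role of convexity is now played by the following special case of
Szeg\H o's inequality for alternating sums.

\begin{lemma}\label{lemma:szego}
Let $m\ge3$ be odd, and let $1\le i_1<\dots<i_m\le d-1$. Put
$t=i_1-i_2+\dots+i_m$ and $q=i_1^2-i_2^2+\dots+i_m^2$. Then $1\le t\le d-1$ and
$t^2<q\le(d-1)^2$.
\end{lemma}
\begin{proof}
The set $U=[0,i_1]\cup[i_2,i_3]\cup\dots\cup[i_{m-1},i_m]$ is contained in
$[0,d-1]$, has measure $t$, and $q=\int_U2x\,dx$. Since $U$ has a gap followed
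by an interval of positive length, $q>\int_0^t2x\,dx=t^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F$ be $G_H$ without its edges of color $0$, mapped identically into
$G_H$. Order the edges of $F$ by color, breaking ties arbitrarily. Every vertex
is in $P$, and its partner is its neighbor along the edge of color $0$. We show
that this frame is good. All lists are subsets of $A$, so (a) holds.

For (b) take a test walk with edge colors $i_1,\dots,i_m$, where $m\ge3$ is
odd. Only $i_1$ and $i_m$ can be zero, and the non-zero colors strictly
increase. The walk starts in $A$. If its endpoints were joined by an edge of
color $j$, we would have
$$
    \gamma_{i_1}-\gamma_{i_2}+\dots+\gamma_{i_m}=\gamma_j .
$$
There are three cases.
\begin{itemize}
\item Both $i_1$ and $i_m$ are zero. Then the third coordinate on the left is
$2$, which is impossible.
\item Exactly one of them is zero. The third coordinate gives $j=0$, and we
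can cancel $\gamma_0$. The first coordinate of what remains is an alternating
sum of a positive even number of increasing integers from $[1,d-1]$. Its
absolute value is between $1$ and $d-1$, so it is not zero modulo $2d$.
\item Neither is zero. Then $j\ne0$, and in the notation of Lemma
\ref{lemma:szego} we have $t\equiv j\pmod{2d}$ and $q\equiv j^2\pmod{d^2}$. By
the bounds of the lemma both congruences are equalities, contradicting
$q>t^2$.
\end{itemize}
So the frame is good. With $n=|V(G_H)|$, Lemma \ref{lemma:frame} gives
$\sum_vf(v)\ge n(d-1)/2+n$. The matching upper bound on $\cx(G_H)$ is Theorem
\ref{thm:stinson}.
\end{proof}

Let $n(d,g)$ be the least number of vertices of a $d$-regular graph with girth
at least $g$. Erd\H os and Sachs \cite{es} proved
$n(d,g)\le4\sum_{t=1}^{g-2}(d-1)^t$, which is at most $8d^{g-2}$.

\begin{corollary}\label{cor:small}
Let $d\ge2$ and $g\ge3$. There are $d$-regular bipartite graphs of complexity
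exactly $(d+1)/2$
\begin{itemize}
\item[(i)] with girth at least six and $n=12d^3$ vertices; their complexity
exceeds $n^{1/3}/5$;
\item[(ii)] with girth at least $g$ and $12d^3\,n(d,g)\le96d^{g+1}$ vertices.
\end{itemize}
\end{corollary}
\begin{proof}
For (i) let $H$ be two vertices joined by $d$ parallel edges, and note that
$d/2=(n/96)^{1/3}$. For (ii) let $H$ be the bipartite double cover of a
smallest $d$-regular graph of girth at least $g$.
\end{proof}

The number of vertices in (ii) is optimal among $d$-regular graphs up to the
factor $12d^3$, which does not depend on the girth.

\section{Arbitrary graphs of large girth}\label{sec:girth}

\begin{theorem}\label{thm:girth}
Let $G$ have maximal degree $d$, and suppose that one of the following holds:
\begin{itemize}
\item[(i)] $G$ has girth at least $2d+2$;
\item[(ii)] $G$ is bipartite and has girth at least $d+3$;
\item[(iii)] $G$ is the union of $k$ forests and has girth at least $8k+4$.
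\end{itemize}
Then $\cx(G)=\scr(G)$. If, in addition, $G$ is regular, then $\cx(G)=(d+1)/2$.
\end{theorem}

The proof turns a solution of the linear program dual to star covering into a
good frame. This is done in the following lemma.

\begin{lemma}\label{lemma:dual}
Let $G$ be as in Theorem \ref{thm:girth}. Suppose that non-negative integers
$w_v$ on the vertices and $y_e$ on the edges satisfy
\begin{equation}\label{eq:dual}
   \sum_{e\in E(S)}y_e\le\sum_{v\in V(S)}w_v
   \qquad\text{for every star subgraph $S$ of $G$.}
\end{equation}
Then $\sum_vw_vf(v)\ge\sum_ey_e$ in every scheme on $G$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:girth} from Lemma \ref{lemma:dual}]
By linear programming duality, $\scr(G)$ is the maximum of $\sum_ey_e$ over
non-negative real solutions of (\ref{eq:dual}) with $\sum_vw_v=1$. Take a
rational optimum and clear the denominators. The lemma gives
$\sum_vw_vf(v)\ge\scr(G)\sum_vw_v$, hence $\cx(G)\ge\scr(G)$. The reverse
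inequality is Theorem \ref{thm:stinson}.

If $G$ is $d$-regular on $n$ vertices, then $w_v=d$ and $y_e=d+1$ satisfy
(\ref{eq:dual}), because a star has at most $d$ edges. Here
$\sum_ey_e=(d+1)dn/2$ and $\sum_vw_v=dn$, so the lemma gives
$\cx(G)\ge(d+1)/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:dual}]
For each ordered pair $u,v$ of adjacent vertices put
$z_{uv}=\max(0,y_{uv}-w_v)$. Condition (\ref{eq:dual}), applied to the star
with center $u$ and leaves $\{v:z_{uv}>0\}$, gives $\sum_vz_{uv}\le w_u$.
Increase one of these integers at each $u$ so that
$$
   \sum_vz_{uv}=w_u .
$$
We still have $y_{uv}\le w_v+z_{uv}$. For each edge $uv$ let
$m_{uv}=\min(w_u-z_{uv},\,w_v-z_{vu})\ge0$. Then
\begin{equation}\label{eq:m}
  m_{uv}+z_{uv}+z_{vu}=\min(w_u+z_{vu},\,w_v+z_{uv})\ge y_{uv}.
\end{equation}

We now define the frame. Each of the classes $A$ and $B$ contains $w_u$ copies
of every vertex $u$ of $G$, and these copies are mapped to $u$. All vertices of
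$F$ have a partner: in each class, exactly $z_{uv}$ copies of $u$ get the
partner $v$. For each \emph{ordered} pair $u,v$ of adjacent vertices, add a
matching of size $m_{uv}$ between the copies of $u$ in $A$ whose partner is not
$v$ and the copies of $v$ in $B$ whose partner is not $u$. There are enough
such copies by the definition of $m_{uv}$.

At any vertex of $F$ the incident edges map to distinct edges of $G$, and none
of them maps to the edge leading to the partner. Consequently $F$ has maximal
degree at most $d-1$. Moreover, whatever the order of the edges is, the images
of increasing walks and the test walks are non-backtracking.

Next we order the edges so that increasing walks have at most $\ell$ edges. In
cases (i) and (ii) take a proper edge coloring of $F$ with $d-1$ colors, and
order the edges by color. This gives $\ell=d-1$. In case (iii) we argue as in
\cite{rsy}. Split each forest into two star forests, number the resulting $2k$
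star forests, and order the edges of $F$ by the number of the star forest
containing their image. A non-backtracking walk in a star forest has at most
two edges, so we can take $\ell=4k$. In all three cases $G$ has no cycle of
length at most $\ell+3$, and no odd cycle of length at most $2\ell+3$.

By Fact \ref{fact:walk}, every element of $\bar aL(a)$ is joined to $\bar a$ by
a walk of even length at most $\ell+1$. An edge inside this set would give a
closed walk of odd length at most $2\ell+3$, and hence a short odd cycle. This
proves (a). A test walk is non-backtracking, and its length is between $3$ and
$\ell+2$. Together with an edge joining its endpoints it would contain a cycle
of length at most $\ell+3$. This proves (b), so the frame is good.

Lemma \ref{lemma:frame} and (\ref{eq:m}) now give
$$
  2\sum_vw_vf(v)\ge2\sum_{uv\in E}m_{uv}+2\sum_uw_u
   =2\sum_{uv\in E}(m_{uv}+z_{uv}+z_{vu})\ge2\sum_{e\in E}y_e . \qedhere
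$$
\end{proof}

\section{Graphs without four-cycles}\label{sec:c4}

Theorem \ref{thm:girth} needs the girth to grow with the degree. In this
section we prove a weaker, but still polynomial, bound when only four-cycles
are excluded. The \emph{degeneracy} of a graph is the largest minimal degree
of its subgraphs. A graph of degeneracy $k$ has an orientation with
out-degrees at most $k$. Covering it by the stars of incoming edges shows that
its complexity is at most $k+1$.

\begin{theorem}\label{thm:c4}
If $G$ is bipartite, has no four-cycle, and has degeneracy $k$, then
$\cx(G)\ge\sqrt k/10$.
\end{theorem}

For instance, this applies to the incidence graph of every finite projective
plane. To state the main step, let $A$ and $B$ be subsets of the two vertex
classes of a bipartite graph. For $R\subseteq B$ let $U_R$ be the set of those
vertices of $A$ which have no neighbor in $R$. For $b',b\in B$ put
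$$
  \lambda_R(b',b)=\I(sb';U_R\|U_{Rb})=\I(sb';U_R)-\I(sb';U_{Rb})\ge0 .
$$
This is the amount of information about $sb'$ which is lost when the neighbors
of $b$ are removed from $U_R$.

\begin{lemma}\label{lemma:copy}
If $a\in U_R$ is adjacent to $b_1,\dots,b_r\in B$, then
$$
    f(a)\ge r-\sum_{i<j}\lambda_R(b_i,b_j).
$$
\end{lemma}

We first derive the theorem, by choosing $R$ at random so that the losses are
small on average.

\begin{proof}[Proof of Theorem \ref{thm:c4} from Lemma \ref{lemma:copy}]
Take an induced subgraph of minimal degree $k$. Let $A'$ be its larger vertex
class, and $B$ the other one. By the definition of degeneracy this subgraph
has at most $k(|A'|+|B|)\le2k|A'|$ edges. So the set $A$ of those vertices in
$A'$ which have at most $4k$ neighbors in $B$ satisfies
$|A|\ge|A'|/2\ge|B|/2$. Each $a\in A$ has between $k$ and $4k$ neighbors in
$B$.

Fix a scheme, let $M=\max_vf(v)\ge1$, and put $r=\lceil2M\rceil$, so that
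$2\le r\le3M$. If $r>k$, then $M>k/3$ and we are done. Assume $r\le k$.

Let $a\in U_R$ have $\delta$ neighbors in $B$, and let $\Lambda_a$ be the sum
of $\lambda_R(b',b)$ over the ordered pairs of distinct such neighbors.
Averaging Lemma \ref{lemma:copy} over all sequences of $r$ distinct neighbors
gives
$$
  \frac r2\le r-M\le\frac{r(r-1)}{2\delta(\delta-1)}\,\Lambda_a
   \le\frac{r^2}{2k^2}\,\Lambda_a ,
$$
that is, $\Lambda_a\ge k^2/r$. As there is no four-cycle, a pair $(b',b)$
occurs in $\Lambda_a$ for at most one $a$. Therefore
\begin{equation}\label{eq:lower}
  \Lambda(R):=\sum_{b',b\in B}\lambda_R(b',b)\ge\frac{k^2}r\,|U_R|
  \qquad\text{for every }R\subseteq B.
\end{equation}

Draw elements of $B$ uniformly and independently, and let $R_t$ be the set of
the elements obtained in the first $t$ draws. Put $T=\lceil|B|/(8k)\rceil$. For
$0\le t<T$ a vertex $a\in A$ is missing from $U_{R_t}$ with probability at most
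$4kt/|B|\le1/2$. Thus $\E|U_{R_t}|\ge|B|/4$, and (\ref{eq:lower}) gives
$$
  \sum_{t=0}^{T-1}\E\Lambda(R_t)\ge\frac{|B|}{8k}\cdot\frac{k^2}r\cdot
  \frac{|B|}4=\frac{k\,|B|^2}{32r}.
$$
On the other hand, for a fixed $b'\in B$ the losses telescope:
$$
  \sum_{t=0}^{T-1}\frac1{|B|}\sum_{b\in B}\E\lambda_{R_t}(b',b)
  =\sum_{t=0}^{T-1}\E\big(\I(sb';U_{R_t})-\I(sb';U_{R_{t+1}})\big)
  \le\I(sb';A).
$$
Since $A$ is an independent set, $\I(sb';A)=\I(b';A\|s)\le M$. Summing over
$b'$ we get $\sum_{t<T}\E\Lambda(R_t)\le M|B|^2$. The two estimates yield
$k\le32rM\le96M^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:copy}]
Write $U=U_R$. We adjoin new random variables $W_1,\dots,W_r$, as in the copy
lemma \cite{zy,dfz}. Given the shares of $U$, draw $W_i$ from the conditional
distribution of the pair $(s,b_i)$. The draws are made independently of each
other and of all the remaining variables of the scheme.

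Fix $j$, and let $W=W_1\dots W_{j-1}$. Both $W_j$ and $(s,b_j)$ are
conditionally independent of $W$ given $U$, so the triples $(U,W,W_j)$ and
$(U,W,(s,b_j))$ have the same distribution. As $a\in U$, and $ab_j$ determines
the secret,
\begin{equation}\label{eq:gain}
  \I(a;W_j\|W)=\I(a;sb_j\|W)\ge\I(a;s\|b_jW)=f(s\|b_jW)=1-\I(s;b_jW).
\end{equation}
Let $C=U_{Rb_j}\subseteq U$. The set $b_jC$ is independent, so
$\I(s;b_jC)=0$. Using also $\I(sb_j;W\|U)=0$, we get
$$
  \I(s;b_jW)\le\I(s;W\|b_jC)\le\I(Usb_j;W\|C)=\I(U;W\|C).
$$
The $W_i$ are conditionally independent given $U$, and $(U,W_i)$ is distributed
as $(U,(s,b_i))$. Hence
$$
  \I(U;W\|C)=f(W\|C)-f(W\|U)\le\sum_{i<j}\big(f(W_i\|C)-f(W_i\|U)\big)
   =\sum_{i<j}\lambda_R(b_i,b_j).
$$
Substitute these bounds into (\ref{eq:gain}), and sum over $j$. By the chain
rule the left hand sides add up to $\I(a;W_1\dots W_r)\le f(a)$.
\end{proof}

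\begin{corollary}
A class of graphs without four-cycles has bounded complexity if and only if it
has bounded degeneracy.
\end{corollary}
\begin{proof}
One direction is the upper bound $k+1$. For the other one we use a theorem of
Kwan, Letzter, Sudakov and Tran \cite{klst}: for a fixed graph $H$ and large
$k$, every $H$-free graph of minimal degree at least $k$ has an induced
bipartite subgraph of minimal degree at least $c_H\log k/\log\log k$, where
$c_H>0$. Take the four-cycle as $H$. A scheme on a graph restricts to a scheme
on any induced subgraph, so Theorem \ref{thm:c4} applies.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Stinson's bound is attained by graphs whose size is polynomial in the degree,
and so the largest complexity of a graph on $n$ vertices is
$\Omega(n^{1/3})$. When the girth is large compared to the degree, the
complexity of any graph is its star cover rate, which is the value of a linear
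program.

The natural common strengthening of our theorems is that every $d$-regular
graph of girth at least six has complexity $(d+1)/2$. We could neither prove
nor refute this. For bipartite graphs Theorem \ref{thm:girth} proves it when
the girth is at least $d+3$, while at girth six Theorem \ref{thm:c4} gives only
$\Omega(\sqrt d)$. Even a bound $\Omega(d)$ for projective planes would raise
$n^{1/3}$ to $n^{1/2}$, matching what is known for linear schemes \cite{bgp}.

The true order of the largest complexity remains open between $n^{1/3}$ and
$n/\log n$. Theorem \ref{thm:lines} cannot give a better exponent, since $n$
points and lines in the real plane have $O(n^{4/3})$ incidences \cite{szt}.
Furthermore, Sections \ref{sec:small} and \ref{sec:c4} use privacy only for
coalitions with at most one vertex in the class $B$. For this weaker
requirement shares of size $O(\sqrt n)$ suffice on every bipartite graph, by
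the linear protocol of Gay, Kerenidis and Wee \cite{gkw}. A lower bound beyond
$\sqrt n$ would therefore have to use coalitions with several vertices on both
sides.

\end{document}
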